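\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[NLS with a Faddeev class potential]{The nonlinear Schr\"odinger equation with a Faddeev class potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55; 35B40}
\keywords{Nonlinear Schr\"odinger equation, modified scattering, zero energy resonance, Darboux transformation}

\begin{abstract}
We study small solutions of the cubic Schr\"odinger equation on the line, with a real potential $V$ that has no bound states. We prove sharp decay and modified scattering assuming only that $\jb{x}V\in L^1$ and that $\jb{x}^su_0$ is small in $L^2$ for some $s>1/2$. Neither exponent can be lowered, and no condition is imposed at zero energy. If there is a zero energy resonance with different limits at $\pm\infty$, we show that the nonlinearity damps it. For slightly more localized potentials we find the resulting decay rate $t^{-1/2}(\log t)^{-1/4}$ in the region $|x|\lesssim\sqrt t$, with an explicit constant independent of the data.
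\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The equation}
This paper concerns the long time dynamics of
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu=Hu+\lambda|u|^2u,\qquad H=-\partial_x^2+V,\qquad u(0)=u_0,
\end{equation}
where $(t,x)\in\R\times\R$ and $\lambda=\pm1$. Write $V\in L^1_\gamma$ when $\jb{x}^\gamma V\in L^1$, and let $\Sigma=\{w\in H^1:xw\in L^2\}$. Our standing assumption is
\begin{equation}\label{V}
V\text{ is real},\qquad V\in L^1_1,\qquad H\text{ has no eigenvalues}.
\end{equation}
The Faddeev class $L^1_1$ is the usual setting of linear scattering theory on the line.

Let $\vp$ be the solution of $H\vp=0$ with $\vp(+\infty)=1$. It is positive (Lemma \ref{lemphi}). The potential is \emph{generic} if $\vp$ is unbounded. Otherwise it is \emph{resonant}, and $\ell:=\vp(-\infty)$ exists and is positive. We call the resonance \emph{balanced} if $\ell=1$ and \emph{unbalanced} if $\ell\ne1$. Every $\ell>0$ occurs for some $V\in C_c^\infty$: take $V=\vp''/\vp$ with $\vp$ smooth, positive, and constant near each end.

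\subsection{Previous results}
For $V=0$, small localized solutions decay like $t^{-1/2}$ and scatter after a logarithmic correction of the phase. See Deift and Zhou \cite{DZ}, Hayashi and Naumkin \cite{HN}, Lindblad and Soffer \cite{LS}, Kato and Pusateri \cite{KP}, and Ifrim and Tataru \cite{IT}.

Germain, Pusateri and Rousset \cite{GPR} proved the corresponding result for generic $V\in W^{2,1}\cap L^1_\gamma$ with $\gamma>6$, and data small in $H^3\cap\Sigma$. Their equation is the complex conjugate of \eqref{NLS} with $\lambda=-1$. Related theorems are due to Naumkin \cite{N1}, Delort \cite{De} and, for a delta potential, Masaki, Murphy and Segata \cite{MMS}. For generic potentials and data in $\Sigma$, the decay condition was lowered to $\gamma>5/2$ by Chen and Pusateri \cite{CP1} and to $\gamma>2$ by Stewart \cite{St}. Krieger, Schlag and Widmayer \cite{KSW} treated a repulsive potential with inverse square decay, which lies outside \eqref{V}.

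For resonant potentials, global results have required extra structure: parity or a vanishing condition at zero frequency \cite{De,N2,CP1,St}, or a symmetric resonance, as in Chen and Pusateri \cite{CP2}, where $\gamma>5/2$. Polneau \cite{P} observed that the argument of \cite{CP2} covers balanced resonances. For an arbitrary resonance, $\gamma>5/2$, and data of size $\e$ in $\Sigma$, the main theorem of \cite{P} gives the linear decay rate up to time $\exp(c\e^{-2})$. To our knowledge, global decay and asymptotics in the unbalanced case were open even for $V,u_0\in C_c^\infty$.

\subsection{Motivation}
Threshold resonances arise in the linearization around solitons and kinks, and \eqref{NLS} is a basic model of their interaction with a long range nonlinearity. The time $\exp(c\e^{-2})$ has a dynamical meaning. For $|x|\lesssim\sqrt t$ a linear wave resembles $at^{-1/2}e^{ix^2/4t}\vp(x)$. The nonlinearity tends to rotate it by $|a|^2\log t$ on the right of the origin and by $\ell^2|a|^2\log t$ on the left. If $\ell\neq1$, these rotations become incompatible when $\log t\approx|a|^{-2}$. One must then decide whether the mismatch amplifies the resonance or damps it.

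\subsection{Main result}
The equation is globally well posed in $L^2$ (Section \ref{secred}). We state the asymptotics for $t\to+\infty$, since $\overline{u(-t)}$ is also a solution. Set
\[
\Omega_t(w):=w\,e^{-i\lambda|w|^2\log t}.
\]

\begin{thm}\label{main}
Assume \eqref{V} and let $s>1/2$. There exist $\bar\e,\nu>0$ such that, if
\begin{equation}\label{data}
\|\jb{x}^su_0\|_{L^2}\le\e\le\bar\e,
\end{equation}
the solution of \eqref{NLS} has the following properties.
\begin{itemize}
\item (Decay). For all $t\neq0$,
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\lesssim\e|t|^{-1/2}.
\end{equation}
\item (Modified scattering). There is a function $W$, continuous on $\R\setminus\{0\}$, with $\|W\|_{L^\infty}\lesssim\e$ and $\|W\|_{L^2}=\|u_0\|_{L^2}$, such that for $t\ge1$ and $x\ne0$
\begin{equation}\label{outer}
u(t,x)=\frac{e^{ix^2/4t}}{\sqrt t}\,\Omega_t\big(W(x/t)\big)+O\Big(\frac{\e}{\sqrt t}\min\Big(\frac{|x|}{\sqrt t},\sqrt t\Big)^{-\nu}\Big).
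\end{equation}
The remainder also tends to zero in $L^2_x$.
\item (The self-similar region). There is a function $a(t)=O(\e)$ such that, for every $K$,
\begin{equation}\label{inner}
\lim_{t\to\infty}\ \sup_{|x|\le K\sqrt t}\big|\sqrt t\,e^{-ix^2/4t}u(t,x)-a(t)\vp(x)\big|=0.
\end{equation}
In the generic case $a=0$. In the balanced case $|a(t)|$ has a limit. In the unbalanced case $a(t)\to0$.
\end{itemize}
\end{thm}

Any additional power of decay of $V$ gives rates in the self-similar region.

\begin{thm}\label{rates}
Assume in addition that $V\in L^1_\gamma$ for some $\gamma>1$. After decreasing $\bar\e$, there is $\beta_0>0$ for which the following holds.
\begin{itemize}
\item (Generic and balanced potentials). Let $\Phi=1$ in the generic case and $\Phi=\vp$ in the balanced case. Then $W$ extends continuously to $0$ and, uniformly in $x\in\R$ and $t\geq1$,
\begin{equation}\label{uniform}
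u(t,x)=\frac{e^{ix^2/4t}}{\sqrt t}\,\Phi(x)\,\Omega_t\big(W(x/t)\big)+O(\e t^{-1/2-\beta_0}).
\end{equation}
\item (Unbalanced potentials). Either $|u(t,x)|\lesssim_K\e t^{-1/2-\beta_0}$ on every region $|x|\le K\sqrt t$, $t\geq1$, or, uniformly on every such region as $t\to\infty$,
\begin{equation}\label{law}
|u(t,x)|=\frac{(1+o(1))\,\vp(x)}{\sqrt t\,(\Lambda\log t)^{1/4}},\qquad
\Lambda=12\log2\cdot\frac{\ell^2(1-\ell^2)^2}{(1+\ell^2)^2}.
\end{equation}
The second alternative holds whenever $|\int\vp u_0\,dx|\ge\e^{1+\beta_0}$.
\end{itemize}
\end{thm}

We add some comments on these statements.

\begin{enumerate}
\item {\it Optimality.} The estimate \eqref{decay} fails for $s=1/2$, already when $V=0$. It also fails for a potential without eigenvalues that belongs to $L^1_\gamma$ for every $\gamma<1$, and for any $V\in L^1_1$ with a bound state. See Appendix \ref{secopt}.

\item {\it The data.} No derivative of $u_0$ or $V$ is needed. The asymptotics are formulated in physical space. We do not estimate the distorted Fourier transform of the solution, as is done in \cite{GPR}.

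\item {\it The damping.} The law \eqref{law} is the same for both signs of $\lambda$. It applies to all sufficiently small nonzero multiples of any fixed datum with $\int\vp u_0\ne0$. It shows that \eqref{uniform} is false for unbalanced potentials. Additional logarithmic decay is known for certain nonlinearities without gauge invariance \cite{HN2}. Here the equation is gauge invariant and conserves mass.
\end{enumerate}

\subsection{Ideas of the proof}

\subsubsection{A vector field that changes the operator}
Set
\begin{equation}\label{defs}
q=\vp'/\vp,\qquad D=\partial_x-q,\qquad H_1=DD^*,\qquad J=x+2itD.
\end{equation}
Then $H=D^*D$, and our starting point is the identity
\begin{equation}\label{comm}
(i\partial_t-H_1)J=J(i\partial_t-H)+2(xq)'.
\end{equation}
The assumption $V\in L^1_1$ gives $(xq)'\in L^1$. Together with smoothing estimates for $H_1$, this leads to the scale invariant bound $\|Ju\|_{L^2}\lesssim\e t^{1/4}$.

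The operator $J^*J=4t^2e^{ix^2/4t}He^{-ix^2/4t}$ is the one used by Cuccagna, Georgiev and Visciglia \cite{CGV}. Passing from $H$ to $H_1$ is the classical Darboux transformation; see \cite{LuS} for its use in a long range problem. Smoothing estimates were applied to \eqref{NLS} in \cite{CP2}, and a low frequency version leading to growth $t^{1/4}$ appears in \cite{P}.

\subsubsection{The two regions}
Growth $t^{1/4}$ is too fast for the usual derivation of an asymptotic ODE. For $|x|\gg\sqrt t$ we recover a power of $\sqrt t/|x|$ by estimating finite differences in the variable $x/t$. We then test with flat wave packets, following \cite{IT} and, in the presence of a potential, \cite{St}.

For $|x|\lesssim\sqrt t$ we subtract from $Ju$ the self-similar wave emitted by the resonance. Its feedback on the amplitude gives, in the unbalanced case and to leading order,
\[
t\frac{d}{dt}|a|=-\frac\Lambda4|a|^5 .
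\]
The sign of this term is what makes the estimates global.

\subsubsection{The bootstrap argument}
We may assume $s\le1$. Fix
\[
\mu=s-1/2,\qquad\alpha=\mu/16,\qquad\nu=\alpha/10,
\]
and abbreviate $\|\cdot\|_{L^p}$ to $\|\cdot\|_p$. We approximate the data in the manner of Bona and Smith \cite{BS}. A sequence $(u_{0,n})_{n\ge0}$ in $\Sigma$ is \emph{admissible} if
\begin{equation}\label{adm}
\|u_{0,n}\|_2\le4\e,\qquad\|xu_{0,n}\|_2\le4\e2^{n(1-s)},\qquad\|u_{0,n+1}-u_{0,n}\|_2\le4\e2^{-ns}.
\end{equation}
Every $u_0$ satisfying \eqref{data} is the limit of such a sequence: take $u_{0,n}\in C_c^\infty(-2^n,2^n)$ within $\e2^{-ns}$ of $\mathbf 1_{|x|<2^n}u_0$ in $L^2$. Given an admissible sequence, $u_n$ denotes the solution with datum $u_{0,n}$, and $u$ the solution with datum $u_0=\lim u_{0,n}$. The bootstrap assumption is
\begin{equation}\label{boot}
\sqrt t\,\|u_n(t)\|_\infty\le\e_1\qquad\text{for all }n\ge0,\ 1\le t\le T_*.
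\end{equation}

\begin{prop}\label{propboot}
There are $T_0,C_0\ge1$ and $\bar\e>0$ with the following property. Let $\e\le\bar\e$ and $\e_1=C_0\e$. For every admissible sequence, $\sqrt t\|u(t)\|_\infty\le\e_1/2$ on $(0,T_0]$. If \eqref{boot} holds with $T_*\ge T_0$, the same bound holds on $(0,T_*]$.
\end{prop}

This implies \eqref{decay}. Indeed, the stopped sequence $(u_{0,\min(n,j)})_n$ is admissible, has limit $u_{0,j}$, and inherits \eqref{boot}. So the proposition improves \eqref{boot} for every member of the sequence. A stopped sequence contains finitely many solutions, each continuous in $H^1$, and a continuity argument gives \eqref{boot} for it with any $T_*$. Hence every admissible sequence satisfies \eqref{boot} for all $T_*$, and the proposition applies to $u$.

Until the proposition is proved we assume \eqref{boot} with $\e\le\e_1\ll1$. Unless indicated, implicit constants depend only on $V$ and $s$, and not on $T_0$, $T_*$ or $C_0$.

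\subsubsection{Structure of the proof}
Section \ref{secspec} treats the operators $H$ and $H_1$. Section \ref{secprel} contains the linear estimates, replaces $u$ by a regular approximate solution, and introduces the amplitude $a$. The weighted estimate is proved in Section \ref{secw}. Section \ref{secpt} derives the asymptotic equations and completes the proofs.

\section{Spectral theory in dimension one}\label{secspec}

\subsection{Jost solutions and the distorted Fourier transform}
We use the following classical facts, valid under \eqref{V}; see \cite{DT} and \cite[Chapter 5]{Y}. The operator $H$ is nonnegative, with form domain $H^1$. For real $k$ there are solutions $f_\pm(x,k)$ of $Hf=k^2f$ such that $f_\pm-e^{\pm ikx}$ and its $x$ derivative tend to zero as $x\to\pm\infty$. They satisfy
\[
|f_\pm(0,k)|\lesssim1,\qquad|\partial_xf_\pm(0,k)|\lesssim\jb{k},\qquad f_+(\cdot,0)=\vp.
\]
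The transmission coefficient obeys $|T(k)|\le1$. The potential is generic exactly when $f_\pm(\cdot,0)$ are linearly independent, and then $|T(k)|\lesssim|k|/\jb{k}$. Finally, set
\[
e(x,k)=(2\pi)^{-1/2}\,T(|k|)f_\pm(x,|k|)\qquad\text{for }\pm k>0.
\]
The map $\widetilde\psi\mapsto\int e(\cdot,k)\widetilde\psi(k)\,dk$ is unitary on $L^2$ and conjugates $k^2$ to $H$.

\subsection{Factorization}
Define
\[
m=|(xq)'|\ \text{ in the generic case},\qquad m=|(xq)'|+|q|\ \text{ in the resonant case}.
\]

\begin{lem}\label{lemphi}
We have $\vp\approx1$ on $[0,\infty)$. On $(-\infty,0]$, $\vp\approx1$ in the resonant case and $\vp\approx\jb{x}$ in the generic case. Moreover $|q|\lesssim\jb{x}^{-1}$ and $m\in L^1$. If $V\in L^1_\gamma$ with $1<\gamma\le2$, then $\int_{|x|>L}m\lesssim L^{1-\gamma}$ for $L\geq1$.
\end{lem}

\begin{proof}
Suppose that $\vp(x_0)=0$. Let $Q\ge0$ be the form of $H$, and let $w_L=\mathbf 1_{x>x_0}\vp\,\chi(x/L)$, with $\chi\in C_c^\infty$ equal to $1$ near $0$. Then
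\[
Q(w_L,w_L)=L^{-2}\int_{x_0}^\infty\vp^2\chi'(x/L)^2\,dx\to0.
\]
By Cauchy--Schwarz, $Q(w_L,\phi)\to0$ for every real $\phi\in C_c^\infty$. But $Q(w_L,\phi)=-\vp'(x_0)\phi(x_0)$ for large $L$. Thus $\vp'(x_0)=0$ and $\vp\equiv0$, a contradiction. Hence $\vp>0$, and similarly $\vp_-:=f_-(\cdot,0)>0$.

In the resonant case $\vp=\ell\vp_-$. In the generic case $(\vp/\vp_-)'=c\,\vp_-^{-2}$ with $c\neq0$. This gives the size of $\vp$.

Since $V=q'+q^2$, we have $(xq)'=xV+q(1-xq)$. On a half-line where $\vp$ is bounded, $|q(x)|\lesssim\int_{|y|\ge|x|}|V|$, and the remaining claims follow from Fubini's theorem. In the generic case with $x\le0$, the equation $\vp''=V\vp$ gives $|\vp'|\lesssim1$, so $|q|\lesssim\jb{x}^{-1}$. Also $(\vp-x\vp')'=-xV\vp$, so
\[
|q(1-xq)|\lesssim\jb{x}^{-2}\Big(1+\int_x^0\jb{y}^2|V(y)|\,dy\Big),
\]
and we conclude again by Fubini's theorem.
\end{proof}

Thus $D$ and $D^*=-\partial_x-q$ have domain $H^1$, and as forms $H=D^*D$ and $H_1=H-2q'$. We will use the formulas
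\begin{equation}\label{Jconj}
D=\vp\,\partial_x\,\vp^{-1},\qquad D^*=-\vp^{-1}\partial_x\,\vp,\qquad J=2it\,e^{ix^2/4t}De^{-ix^2/4t}.
\end{equation}

\begin{lem}
For $w\in\Sigma$ and $t>0$,
\begin{equation}\label{sob}
t\|w\|_\infty^2\lesssim\|w\|_2\|Jw\|_2.
\end{equation}
In the generic case, also
\begin{equation}\label{hardy}
\|\jb{x}^{-1}w\|_2+\|\jb{x}^{-1/2}w\|_\infty\lesssim t^{-1}\|Jw\|_2.
\end{equation}
\end{lem}

\begin{proof}
Let $w_1=e^{-ix^2/4t}w$, so that $\|Jw\|_2=2t\|Dw_1\|_2$. In the resonant case, apply the inequality $\|f\|_\infty^2\le\|f\|_2\|f'\|_2$ to $f=w_1/\vp$. In the generic case $w_1(x)=\vp(x)\int_{-\infty}^x\vp^{-1}Dw_1$. Hence
\[
|w_1(x)|\lesssim\jb{x}\int_{-\infty}^x\frac{|Dw_1|}{\jb{y}}\,dy\quad(x\le0),\qquad
|w_1(x)|\lesssim\|Dw_1\|_2+\int_0^x|Dw_1|\,dy\quad(x\ge0).
\]
Hardy's inequality, its dual, and Cauchy--Schwarz give \eqref{hardy}. It follows that $\|w_1'\|_2\lesssim\|Dw_1\|_2$, which gives \eqref{sob}.
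\end{proof}

\subsection{The operator $H_1$}
Neither $\vp$ nor $1/\vp$ belongs to $L^2$, so $D$ and $D^*$ are injective. The polar factor $DH^{-1/2}$ is therefore unitary, and it conjugates $H$ to $H_1$. Set $e_1(x,k)=|k|^{-1}De(x,k)$. A \emph{test wave} is a function
\[
\psi(t,x)=\int e^{-itk^2}e_1(x,k)\widetilde\psi(k)\,dk,\qquad\widetilde\psi\in C_c^\infty(\R\setminus\{0\}),\quad\|\widetilde\psi\|_2\le1.
\]
Test waves solve $i\partial_t\psi=H_1\psi$, and both $\psi$ and $D^*\psi$ are smooth in $t$ with values in $H^1$. At each fixed time they are dense in the unit ball of $L^2$.

\begin{lem}\label{leme1}
We have $|e_1(x,k)|\lesssim1$. In the resonant case, also $|\partial_x(\vp e_1)|\lesssim|k|$.
\end{lem}

\begin{proof}
We have $e'=qe+|k|e_1$ and $e_1'=-qe_1-|k|e$. Hence the logarithmic derivative of $|e|^2+|e_1|^2$ is at most $2|q|$ in absolute value. This quantity tends to $|T(|k|)|^2/\pi$ at one end of the line. In the resonant case $q\in L^1$, so $e$ and $e_1$ are bounded, and $(\vp e_1)'=-|k|\vp e$.

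In the generic case let $Y=(|e'|^2+k^2|e|^2)^{1/2}$. The bound on $T$ gives $Y(0)+|e(0,k)|\lesssim|k|$, while
\[
|Y'(x)|\le|V||e|\le|V|\Big(|e(0,k)|+|x|\sup_{|y|\le|x|}Y(y)\Big).
\]
Gronwall's lemma gives $Y\lesssim|k|$, and then $|e|\lesssim|k|\jb{x}$. Thus $|e'-qe|\lesssim|k|$.
\end{proof}

\section{Preliminary results}\label{secprel}

\subsection{Linear estimates}

\begin{lem}
Let $\psi$ be a test wave and $k_0>0$. Let $\psi_{\rm lo}$ and $\psi_{\rm hi}$ be the contributions of $|k|\le k_0$ and $|k|>k_0$. For every $x$ and every interval $I$,
\begin{gather}
\|\psi_{\rm hi}(\cdot,x)\|_{L^2_t}\lesssim k_0^{-1/2},\qquad
\|\psi_{\rm lo}(\cdot,x)\|_{L^\infty_t}\lesssim k_0^{1/2},\qquad
\|\partial_t\psi_{\rm lo}(\cdot,x)\|_{L^2_t}\lesssim k_0^{3/2},\label{sm1}\\
\|\psi(\cdot,x)\|_{L^2(I)}\lesssim|I|^{1/4}.\label{sm2}
\end{gather}
In the resonant case,
\begin{equation}\label{sm3}
\|\vp(x)\psi(\cdot,x)-\vp(0)\psi(\cdot,0)\|_{L^2_t}\lesssim|x|^{1/2}.
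\end{equation}
\end{lem}

\begin{proof}
Plancherel's theorem in the variable $k^2$ gives $\|\int e^{-itk^2}f(k)\,dk\|_{L^2_t}\lesssim\||k|^{-1/2}f\|_2$. With Lemma \ref{leme1} and Cauchy--Schwarz, this proves \eqref{sm1}. The choice $k_0=|I|^{-1/2}$ gives \eqref{sm2}. For \eqref{sm3}, use
$|\vp(x)e_1(x,k)-\vp(0)e_1(0,k)|\lesssim\min(1,|kx|)\le|kx|^{1/2}$.
\end{proof}

The equation $(i\partial_t-H_1)r=G$, for $r\in C_tL^2$, will mean that $i\frac d{dt}\jb{r,\psi}=\jb{G,\psi}$ for all test waves. On $I=[t_1,t_2]$ it implies
\begin{equation}\label{energy}
\|r(t_2)\|_2\le\|r(t_1)\|_2+\|G\|_I,\qquad\|G\|_I:=\sup_\psi\Big|\int_I\jb{G,\psi}\,dt\Big|.
\end{equation}
By \eqref{sm2}, with $\delta_0$ the Dirac mass at $x=0$,
\begin{equation}\label{dual}
\|G_1+G_2+c(t)\delta_0\|_I\lesssim\|G_1\|_{L^1_tL^2_x}+|I|^{1/4}\big(\|G_2\|_{L^1_xL^2_t}+\|c\|_{L^2_t}\big).
\end{equation}

\begin{lem}\label{lemcomm}
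Let $w\in C_t\Sigma$, and suppose that $G=(i\partial_t-H)w$ is piecewise continuous in $\Sigma$. Then $(i\partial_t-H_1)Jw=JG+2(xq)'w$. In the resonant case, also $i\frac d{dt}\int\vp w\,dx=\int\vp G\,dx$.
\end{lem}

\begin{proof}
Since $D^*\psi$ solves the linear equation for $H$, we have $(i\partial_t-H_1)Dw=DG$. With $x_L=L\tanh(x/L)$, the forms of $H$ and $H_1$ give
\[
i\frac d{dt}\jb{x_Lw,\psi}=\int\Big(x_L'(w'\bar\psi-w\bar\psi')+2q'x_Lw\bar\psi+x_LG\bar\psi\Big)dx.
\]
As $xq'\in L^1+L^\infty$, we may let $L\to\infty$ and get $(i\partial_t-H_1)(xw)=xG+2w'+2xq'w$. Adding $(i\partial_t-H_1)(2itDw)=2itDG-2w'+2qw$ proves the first claim. For the second, test the equation against $\vp\chi(x/L)$ and use $\|D(\vp\chi(\cdot/L))\|_2\lesssim L^{-1/2}$.
\end{proof}

\subsection{Reduction to a regular approximate solution}\label{secred}
Since $V\in L^1$, the term $Vu$ can be placed in the dual Strichartz space $L^{4/3}_tL^1_x$ on short intervals. The standard argument of \cite{Ts} then gives, for $u_0\in L^2$, a unique global solution in $C_tL^2\cap L^4_{\rm loc}L^\infty$. It conserves mass and depends continuously on $u_0$. For small data, $\|u\|_{L^4(I;L^\infty)}\lesssim\|u_0\|_2$ when $|I|\le1$. Since the form domain of $H$ is $H^1$, data in $\Sigma$ give solutions in $C_t\Sigma$.

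Write $N(w)=|w|^2w$. A direct computation gives
\begin{equation}\label{leib}
JN(w)=2|w|^2Jw-w^2\overline{Jw}+4itqN(w).
\end{equation}
Let $d_n=u_{n+1}-u_n$. On a fixed interval $[0,T_0]$, Gronwall's lemma gives
\begin{equation}\label{local0}
\|d_n\|_2\lesssim_{T_0}\e2^{-ns},\qquad\|Ju_n\|_2\lesssim_{T_0}\e2^{n(1-s)}.
\end{equation}
Here we used the $L^4_tL^\infty_x$ bound and, for the second estimate, Lemma \ref{lemcomm} and \eqref{energy}--\eqref{leib}. By \eqref{sob}, $\sqrt t\|d_n\|_\infty\lesssim_{T_0}\e2^{-n\mu}$. Summing, and applying \eqref{sob} to the first member of the sequence, we get
\begin{equation}\label{local}
\sqrt t\,\|u(t)\|_\infty+\sup_n\sqrt t\,\|u_n(t)\|_\infty\le C(T_0)\e,\qquad0<t\le T_0.
\end{equation}

For $4^n\le t\le4^{n+1}$ we define
\[
U=u_n+\vartheta d_n,\qquad\vartheta=\frac{t-4^n}{3\cdot4^n},\qquad R=(i\partial_t-H)U-\lambda N(U).
\]
Then $U\in C([1,\infty);\Sigma)$, and $R$ is piecewise continuous in $\Sigma$.

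\begin{prop}\label{propU}
Under \eqref{boot}, for $1\le t\le T_*$,
\begin{gather}
\sqrt t\,\|U\|_\infty+t^{-1/4}\|JU\|_2\lesssim\e_1,\label{U1}\\
t^{1/4}\|u-U\|_2+\sqrt t\,\|u-U\|_\infty+t^{5/4}\|R\|_2+t^{3/2}\|R\|_\infty\lesssim\e_1t^{-\alpha},\label{U2}\\
JR=R_1+R_2,\qquad\|R_1\|_2\lesssim\e_1t^{-3/4-\alpha},\qquad|R_2|\lesssim\e_1t^{-1/2-\alpha}m.\label{U3}
\end{gather}
In the resonant case,
\begin{equation}\label{U4}
\Big|\int\vp U(t)\,dx-\int\vp u_0\,dx\Big|\lesssim\e t^{-\mu/2}+\e^2\e_1\sqrt t,\qquad\|u_0\|_1\lesssim\e.
\end{equation}
\end{prop}

\begin{proof}
Suppose that $w_1,w_2\in\Sigma$ satisfy $|w_j|\le\e_1t^{-1/2}$, and let $w=w_1-w_2$. By \eqref{leib}, $J(N(w_1)-N(w_2))=G_1+G_2$ with
\begin{equation}\label{diff}
\|G_1\|_2\lesssim\e_1^2t^{-1}\|Jw\|_2+\e_1t^{-1/2}\|w\|_\infty\|Jw_2\|_2,\qquad|G_2|\lesssim\e_1^2m|w|.
\end{equation}
The term containing $q$ is put in $G_2$ in the resonant case, and in $G_1$, using \eqref{hardy}, in the generic case.

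Let $\kappa=C\e_1^2\le\mu/100$. Use Lemma \ref{lemcomm}, \eqref{energy}, \eqref{dual} on dyadic intervals, and \eqref{diff} with $w_2=0$. Starting from \eqref{local0} at time $1$, we obtain
\[
\|Ju_n(t)\|_2\le C\e2^{n(1-s)}+C\e_1t^{1/4}+\kappa\int_1^t\|Ju_n(\tau)\|_2\frac{d\tau}\tau.
\]
Hence $\|Ju_n\|_2\lesssim\e_1(2^{n(1-s)}t^\kappa+t^{1/4})$. The $L^2$ energy estimate gives $\|d_n\|_2\lesssim\e2^{-ns}t^\kappa$.

Now let $1\le t\le\min(T_*,4^{n+1})$. Then $\|Ju_n\|_2+\|Ju_{n+1}\|_2\lesssim\e_12^{n/2}$, and \eqref{sob} gives $\sqrt t\|d_n\|_\infty\lesssim\e_12^{-n\mu/4}$. Applying the preceding argument to $Jd_n$, with \eqref{diff}, yields
\[
\|Jd_n(t)\|_2\lesssim\e_1t^\kappa\big(2^{n(1-s)}+(n+1)2^{n/2-n\mu/4}\big).
\]
Altogether, on this time interval,
\begin{equation}\label{dn}
2^{n/2}\|d_n\|_2+\sqrt t\,\|d_n\|_\infty+2^{-n/2}\|Jd_n\|_2\lesssim\e_14^{-n\alpha}.
\end{equation}
On $[4^n,4^{n+1}]$ we have $u-U=\sum_{j\ge n}d_j-\vartheta d_n$ and
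\[
R=i\vartheta'd_n+\lambda\vartheta\big(N(u_{n+1})-N(u_n)\big)-\lambda\big(N(U)-N(u_n)\big).
\]
Thus \eqref{U1}--\eqref{U3} follow from \eqref{dn}, \eqref{diff} and the bound on $Ju_n$.

Finally, $\|w\|_1^2\lesssim\|w\|_2\|xw\|_2$ and \eqref{adm} give $\|u_{0,n}-u_0\|_1\lesssim\e2^{-n\mu}$ and $\|u_0\|_1\lesssim\e$. By Lemma \ref{lemcomm}, $|\frac d{dt}\int\vp u_n|\lesssim\e^2\|u_n\|_\infty$. This proves \eqref{U4}.
\end{proof}

\subsection{Rescaled variables}
We use $y=x/t$ and $z=x/\sqrt t$, and write
\begin{equation}\label{vg}
U(t,x)=\frac{e^{ix^2/4t}}{\sqrt t}\,v(t,y)=\frac{e^{iz^2/4}}{\sqrt t}\,\vp(x)\,g(t,z),\qquad X(t)=t^{-1/4}\|JU(t)\|_2.
\end{equation}
The function $v$ solves
\begin{equation}\label{veq}
i\partial_tv+t^{-2}\partial_y^2v=V(ty)v+\lambda t^{-1}N(v)+R_v,\qquad t^{5/4}\|R_v\|_2+t\|R_v\|_\infty\lesssim\e_1t^{-\alpha}.
\end{equation}
Since $\partial_yv=\sqrt t\,e^{-ix^2/4t}(\frac1{2i}JU+tqU)$, $|q|\lesssim\jb{x}^{-1}$ and $V\in L^1_1$,
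\begin{equation}\label{vb}
|v|\lesssim\e_1,\qquad\|\partial_yv\|_{L^2(|y|\ge t^{-1/2})}\lesssim\e_1t^{1/4},\qquad\int_{|y|\ge y_0}|V(ty)|\,dy\lesssim\frac1{t^2y_0}.
\end{equation}
The function $g$ is used only in the resonant case. There, by \eqref{Jconj},
\begin{equation}\label{gb}
JU=2i\,e^{iz^2/4}\vp\,\partial_zg,\qquad|g|\lesssim\e_1,\qquad\|\partial_zg\|_{L^2_z}\approx X\lesssim\e_1.
\end{equation}

Errors will be measured by
\begin{equation}\label{eta}
\eta(t)=t^{-\alpha}+\int m(x)\min\Big(\frac{x^2}t,\frac t{x^2}\Big)^{1/8}dx.
\end{equation}
The function $t^{1/8}\eta$ is nondecreasing and $t^{-1/8}\eta$ is nonincreasing. Since $m\in L^1$,
\begin{equation}\label{etaint}
\lim_{t\to\infty}\eta(t)=0,\qquad\int_1^\infty\eta(t)\frac{dt}t<\infty.
\end{equation}
In the resonant case, comparing $xq$ with its average over $[x,2x]$ gives $|xq(x)|\lesssim|\int_x^{2x}m|\lesssim\eta(x^2)$ for $|x|\geq1$. Therefore
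\begin{equation}\label{qeta}
\sqrt t\,|q(x)|\lesssim\eta(t)|z|^{-3/4}\qquad\text{for }|x|\ge\sqrt t\geq1.
\end{equation}

\subsection{The amplitude of the resonance}\label{secamp}
In this subsection $V$ is resonant. Let
\[
E(z)=\int_z^\infty e^{i\sigma^2/4}d\sigma,\qquad E(0)=\sqrt\pi e^{i\pi/4},\qquad|E(z)|\lesssim\jb{z}^{-1}\quad(z\ge0).
\]
Set $\rho=\vp^2$, and define the following functions of time:
\begin{gather*}
\rho_\pm=\rho(\pm\sqrt t),\qquad\Delta=\rho_+-\rho_-,\qquad\theta_\pm=\frac{\rho_\pm}{\rho_++\rho_-},\qquad\rho_*=\theta_+\rho_++\theta_-\rho_-,\\
a=\frac{\int\vp U\,dx}{E(0)(\rho_++\rho_-)},\qquad\omega=\lambda\rho_*|a|^2,\qquad b=\frac{\lambda\Delta|a|^2a}{\rho_+^{-1}+\rho_-^{-1}}.
\end{gather*}
We have
\begin{equation}\label{rho}
|t\dot\rho_\pm|+\big\|\jb{z}^{-1}(\rho(\sqrt tz)-\rho_\pm)\big\|_{L^2(\pm z>0)}\lesssim\eta.
\end{equation}
The first bound follows from \eqref{qeta}. For the second, write the difference as an integral of $\rho'=O(m)$ and use Minkowski's inequality.

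For bounded $G$ with $G'\in L^2$, define
\[
M_\pm[G]=G(0)\pm\frac1{E(0)}\int_0^\infty G'(\pm z)E(z)\,dz.
\]
If also $G\in L^1$, this equals $E(0)^{-1}\int_0^\infty G(\pm z)e^{iz^2/4}dz$.

\begin{lem}\label{lemamp}
Let $h=g-a$. Then $|a|\lesssim\e_1$, and
\begin{gather}
\sum_\pm\theta_\pm M_\pm[h]=O(\e_1\eta),\qquad|h(t,0)|+\|\jb{z}^{-1}h\|_{L^2_z}\lesssim X+\e_1\eta,\label{h}\\
it\dot a=\omega a+\lambda\sum_\pm\theta_\pm\rho_\pm\big(2|a|^2M_\pm[h]+a^2M_\pm[\bar h]\big)+O(\e_1X^2+\e_1\eta).\label{a1}
\end{gather}
In particular,
\begin{equation}\label{a2}
|it\dot a-\omega a|+\Big|t\frac d{dt}|a|\Big|\lesssim\e_1^2X+\e_1\eta.
\end{equation}
\end{lem}

\begin{proof}
We claim that, for $G\in H^1\cap L^1$ and $j=1,2$,
\begin{equation}\label{freeze}
\int\rho(\sqrt tz)^jG(z)e^{iz^2/4}dz=E(0)\sum_\pm\rho_\pm^jM_\pm[G]+O\big(\eta(\|G\|_\infty+\|G'\|_2)\big).
\end{equation}
By Fubini's theorem, the error on $z>0$ equals
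\[
\int_{\sqrt t}^\infty(\rho^j)'(x)\int_{x/\sqrt t}^\infty Ge^{iz^2/4}\,dz\,dx-\int_0^{\sqrt t}(\rho^j)'(x)\int_0^{x/\sqrt t}Ge^{iz^2/4}\,dz\,dx.
\]
The first inner integral is $O((\sqrt t/x)^{1/2}(\|G\|_\infty+\|G'\|_2))$, by integration by parts against $E$. The second is $O(\|G\|_\infty x/\sqrt t)$. The side $z<0$ is the same, so \eqref{freeze} holds.

Since $\int\vp U\,dx=\int\rho ge^{iz^2/4}dz$, we get $a=\sum\theta_\pm M_\pm[g]+O(\e_1\eta)$. This gives $|a|\lesssim\e_1$ and \eqref{h}, using $|M_\pm[h]-h(t,0)|\lesssim X$ and Hardy's inequality.

Next, by Lemma \ref{lemcomm},
\[
it\frac d{dt}\int\vp U\,dx=\lambda\int\rho^2N(g)e^{iz^2/4}dz+t\int\vp R\,dx.
\]
Write $R=t^{-1/2}e^{iz^2/4}\vp G$. Then $\int\vp R\,dx=\int\rho Ge^{iz^2/4}dz$, and $|\partial_zG|\approx|JR|$. Integration by parts against $E$ on each half-line gives
\[
\Big|\int\vp R\,dx\Big|\lesssim\sqrt t\,\|R\|_\infty+t^{-1/4}\|R_1\|_2+t^{-1/2}\|R_2\|_1\lesssim\e_1t^{-1-\alpha}.
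\]
With \eqref{freeze} and \eqref{rho}, we obtain $it\dot a=\lambda\sum\theta_\pm\rho_\pm M_\pm[N(g)]+O(\e_1\eta)$.

Expand $N(g)=N(a)+2|a|^2h+a^2\bar h+Q$, where $|Q|\lesssim\e_1|h|^2$ and $|\partial_zQ|\lesssim\e_1|h||\partial_zh|$. By \eqref{h}, $|M_\pm[Q]|\lesssim\e_1(X+\e_1\eta)^2$. This proves \eqref{a1}. Since $\omega$ is real, \eqref{a2} follows.
\end{proof}

The wave emitted by the resonance has the following profile, constructed in Appendix \ref{secTheta}.

\begin{lem}\label{lemTheta}
For small real $\omega$ there are functions $\Theta_\omega,S_\omega$ on $[0,\infty)$, depending smoothly on $\omega$, such that
\begin{equation}\label{Theta}
\Theta_\omega'+\tfrac i2z\Theta_\omega=S_\omega,\qquad S_\omega'=\omega(\Theta_\omega+\overline{\Theta_\omega}),\qquad S_\omega(0)=1,
\end{equation}
with $|\Theta_\omega|+|\partial_\omega\Theta_\omega|\lesssim\jb{z}^{-1}$ and $|S_\omega|\lesssim1$. Moreover,
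\begin{equation}\label{const}
\frac1{E(0)}\int_0^\infty(2\Theta_\omega+\overline{\Theta_\omega})E\,dz=-\frac\pi2-3i\log2+O(|\omega|).
\end{equation}
\end{lem}

\section{Weighted estimate}\label{secw}

In the resonant case, define
\[
P(t,x)=2ib(t)\,\vp(x)^{-1}e^{iz^2/4}\,\Theta_{\omega(t)}(|z|).
\]
In the generic case set $a=\Delta=P=0$. In both cases let $Z(t)=t^{-1/4}\|JU-P\|_2$. Then
\begin{equation}\label{XZ}
X\lesssim Z+|\Delta||a|^3,\qquad Z\lesssim\e_1.
\end{equation}
This section establishes the following improvement of \eqref{U1}.

\begin{prop}\label{propw}
Under \eqref{boot}, for $1\le t\le T_*$,
\[
Z\lesssim\Delta^2|a|^5+\e_1\eta,\qquad X\lesssim|\Delta||a|^3+\e_1\eta.
\]
\end{prop}

Below, $I=[t_1,t_2]\subset[1,T_*]$ is any interval with $t_2\le2t_1$. For a function $\sigma(t)\geq0$, we write $G=\cO(\sigma)$ if $\|G\|_I\lesssim t_1^{1/4}\sup_I\sigma$ for all such $I$. By \eqref{dual}, each of the following conditions implies $G=\cO(\sigma)$:
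\begin{equation}\label{crit}
\|G\|_2\lesssim t^{-3/4}\sigma;\qquad|G|\lesssim t^{-1/2}\sigma m;\qquad G=c(t)\delta_0\text{ with }|c|\lesssim t^{-1/2}\sigma.
\end{equation}
Let $\sigma^*(t)=\sup_{1\le\tau\le t}\tau^{1/8}\sigma(\tau)$, so that $\eta^*=t^{1/8}\eta\geq1$. Summing \eqref{energy} over dyadic intervals shows that $(i\partial_t-H_1)r=\cO(\sigma)$ implies
\begin{equation}\label{sum}
t^{-1/8}\|r(t)\|_2\lesssim\|r(1)\|_2+\sigma^*(t).
\end{equation}

\subsection{Localized sources}
In the resonant case, a localized source acts like a point mass.

\begin{lem}\label{lemconc}
Let $V$ be resonant. Suppose that $|n(x)|\lesssim m(x)$, that $|c(t,z)|\lesssim\e_1$, and that $|c(t,z)-c(t,0)|\lesssim\e_1|z|^{1/2}$ for $|z|\le1$. Then
\[
\mathbf 1_{|x|\le\sqrt t}\,\frac{\vp(x)n(x)c(t,z)}{\sqrt t}=\frac{\vp(0)c(t,0)}{\sqrt t}\Big(\int_{|x|\le\sqrt t}n\,dx\Big)\delta_0+\cO(\e_1\eta).
\]
If $|n|\lesssim|q|$, the cutoff on the left can be omitted.
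\end{lem}

\begin{proof}
Pair the difference of the two main terms with a test wave and integrate over $I$. The result is bounded by
\[
\int_{|x|\le\sqrt{2t_1}}|n(x)|\,\big\|c(t,x/\sqrt t)\vp(x)\bar\psi(t,x)-c(t,0)\vp(0)\bar\psi(t,0)\big\|_{L^2(I)}\,dx.
\]
By \eqref{sm2} and \eqref{sm3}, the norm is $O(\e_1|x|^{1/2})$. So the integral is $O(\e_1t_1^{1/4}\eta(t_1))$. For the last claim, \eqref{qeta} gives $\|q\|_{L^2(|x|\ge\sqrt t)}\lesssim t^{-1/4}\eta$, and \eqref{crit} applies.
\end{proof}

We now estimate the linear error in \eqref{comm}. For $|x|\gg\sqrt t$ we need the time oscillation of $U$, because the tails of $m$ have no prescribed decay rate.

\begin{lem}\label{lemlin}
In both the generic and the resonant case, $(xq)'U=\cO(\e_1\eta)$.
\end{lem}

\begin{proof}
{\it Step 1: $|x|\le4\sqrt{t_1}$.} In the generic case, \eqref{hardy} and \eqref{U1} give $\sqrt t|U|\lesssim\e_1(\jb{x}/\sqrt t)^{1/2}$, and \eqref{dual} suffices. In the resonant case, use Lemma \ref{lemconc} with $n=(xq)'$ and $c=e^{iz^2/4}g$. Here $\int_{|x|\le\sqrt t}n=O(\eta)$ by \eqref{qeta}. The remaining region is covered by \eqref{dual}, since $\int_{\sqrt{t_1}\le|x|\le4\sqrt{t_1}}m\lesssim\eta(t_1)$.

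{\it Step 2: $|x|\ge4\sqrt{t_1}$.} Fix $x$ and put $L=|x|/\sqrt{t_1}\ge4$. It suffices to prove
\begin{equation}\label{osc}
\Big|\int_IU(t,x)\bar\psi(t,x)\,dt\Big|\lesssim\e_1t_1^{1/4}L^{-1/2}.
\end{equation}
Let $v^\flat$ be a mollification of $v$ in $y$ at scale $\xi=(L\sqrt{t_1})^{-1}$. Near $y=x/t$ it involves only values with $|y|\ge t^{-1/2}$. By \eqref{veq} and \eqref{vb}, at this point
\begin{gather*}
|v-v^\flat|\lesssim\e_1L^{-1/2},\qquad|\partial_yv^\flat|\lesssim\e_1t^{1/4}\xi^{-1/2},\\
|\partial_tv^\flat|\lesssim\e_1\big(t^{-7/4}\xi^{-3/2}+t^{-3/2}\xi^{-1}+t^{-1}\big).
\end{gather*}
Hence $\Gamma(t)=v^\flat(t,x/t)$ satisfies $|\Gamma|\lesssim\e_1$ and $|\dot\Gamma|\lesssim\e_1L^{3/2}/t_1$.

Split $\psi$ at $k_0=L/\sqrt{t_1}$. By \eqref{sm1} and \eqref{sm2}, replacing $v$ by $\Gamma$ and $\psi$ by $\psi_{\rm lo}$ in \eqref{osc} costs $O(\e_1t_1^{1/4}L^{-1/2})$. Also $\|\psi_{\rm lo}(\cdot,x)\|_{L^2(I)}\lesssim t_1^{1/4}$. Now integrate by parts, using $e^{ix^2/4t}=4it^2x^{-2}\partial_te^{ix^2/4t}$:
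\[
\Big|\int_It^{-1/2}e^{ix^2/4t}\,\Gamma\,\overline{\psi_{\rm lo}}\,dt\Big|
\lesssim\frac{\e_1\sqrt{t_1}}{L^2}\Big(k_0^{1/2}+L^{3/2}t_1^{-1/4}+\sqrt{t_1}\,k_0^{3/2}\Big)\lesssim\e_1t_1^{1/4}L^{-1/2}.\qedhere
\]
\end{proof}

Let $\mathcal Lp=\lambda(2|U|^2p-U^2\bar p)$. Lemmas \ref{lemcomm} and \ref{lemlin}, with \eqref{leib} and \eqref{U3}, give
\begin{equation}\label{JU}
(i\partial_t-H_1-\mathcal L)JU=4i\lambda tqN(U)+\cO(\e_1\eta).
\end{equation}

\subsection{The generic case}
By \eqref{hardy} and \eqref{crit}, both $\mathcal LJU$ and $tqN(U)$ are $\cO(\e_1^2X)$. Then \eqref{JU} and \eqref{sum} give $X^*\lesssim\e_1^2X^*+\e_1\eta^*$. Hence $X\lesssim\e_1\eta$, which is Proposition \ref{propw} in this case.

\subsection{The resonant case}
Set $B=\Delta^2|a|^5$ and $\sigma=\e_1^2Z+B+\e_1\eta$.

\medskip\noindent{\it Step 1: The source in \eqref{JU}.}
We have $4tqN(U)=2t^{-1/2}\vp\rho'e^{iz^2/4}N(g)$, and $\int_{|x|\le\sqrt t}\rho'=\Delta$. By \eqref{h} and \eqref{XZ},
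\[
|\Delta|\,|N(g(t,0))-N(a)|\lesssim|\Delta|\big(|a|^2|h(t,0)|+|h(t,0)|^3\big)\lesssim\sigma.
\]
Lemma \ref{lemconc} therefore gives
\begin{equation}\label{src}
(i\partial_t-H_1-\mathcal L)JU=2i\lambda t^{-1/2}\vp(0)\Delta N(a)\,\delta_0+\cO(\sigma).
\end{equation}

\medskip\noindent{\it Step 2: $P$ satisfies the same equation.}
Write $\Theta=\Theta_\omega(|z|)$, $S=S_\omega(|z|)$ and $\Pi=\vp P=2ibe^{iz^2/4}\Theta$. By \eqref{Jconj} and \eqref{Theta},
\[
H_1P=-\vp\,\partial_x(\rho^{-1}\partial_x\Pi),\qquad\partial_x\Pi=2ibt^{-1/2}\sgn(x)e^{iz^2/4}S.
\]
For any function $f(t,z)$,
\[
(i\partial_t+\partial_x^2)\big(e^{iz^2/4}f\big)=t^{-1}e^{iz^2/4}\Big(it\partial_tf+\partial_z\big(\partial_zf+\tfrac i2zf\big)\Big),
\]
where $\partial_tf$ on the right is taken at fixed $z$. Taking into account the jump of $\partial_x\Pi$ at $0$, we find
\begin{equation}\label{Peq}
(i\partial_t-H_1-\mathcal L)P=\frac{2ib}{\sqrt t}\Big[\frac{2\delta_0}{\vp(0)}+\vp\,(\rho^{-1})'\sgn(x)e^{iz^2/4}S\Big]+\frac{2ie^{iz^2/4}}{t\vp}\,\mathcal R,
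\end{equation}
where, because $\omega b=\lambda\rho_*a^2\bar b$,
\[
\mathcal R=(it\dot b-\omega b)\Theta+itb\dot\omega\,\partial_\omega\Theta+2\lambda(\rho_*|a|^2-\rho|g|^2)b\Theta+\lambda(\rho_*a^2-\rho g^2)\overline{b\Theta}.
\]
To justify \eqref{Peq} against a test wave, first test against $\chi(x/L)\psi$. The commutator terms vanish as $L\to\infty$, since $P\in C_tL^2$ and $\psi\in C_tH^1$.

Apply Lemma \ref{lemconc} with $n=(\rho^{-1})'\sgn x$, for which $\int_{|x|\le\sqrt t}n=\rho_+^{-1}+\rho_-^{-1}-2\rho(0)^{-1}$. The first term on the right of \eqref{Peq} becomes
\[
2it^{-1/2}\vp(0)\,b\,(\rho_+^{-1}+\rho_-^{-1})\,\delta_0+\cO(\e_1\eta).
\]
By the definition of $b$, this is the point source in \eqref{src}.

It remains to bound $\mathcal R$. By \eqref{a2} and \eqref{rho},
\[
|it\dot b-\omega b|+|tb\dot\omega|\lesssim\e_1^2|\Delta||a|^2X+\e_1\eta\lesssim\sigma.
\]
For $\pm z>0$, the coefficients $\rho_*|a|^2-\rho|g|^2$ and $\rho_*a^2-\rho g^2$ are bounded by a constant times $|a|^2(|\Delta|+|\rho-\rho_\pm|)+\e_1|h|$. We use $|\Theta|\lesssim\jb{z}^{-1}$, \eqref{rho}, \eqref{h} and \eqref{XZ} to get
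\[
\|\mathcal R\|_{L^2_z}\lesssim\sigma+|\Delta||a|^3\big(|\Delta||a|^2+\e_1X+\eta\big)\lesssim\sigma.
\]
By \eqref{crit}, the last term of \eqref{Peq} is $\cO(\sigma)$.

\medskip\noindent{\it Step 3: Conclusion.}
Let $r=JU-P$. Since $\mathcal Lr=\cO(\e_1^2Z)$, Steps 1 and 2 give $(i\partial_t-H_1)r=\cO(\sigma)$. By \eqref{sum}, after absorbing $\e_1^2Z^*$,
\begin{equation}\label{Zstar}
Z^*\lesssim B^*+\e_1\eta^*.
\end{equation}
The function $B$ varies slowly: \eqref{a2}, \eqref{rho} and \eqref{XZ} give $|t\dot B|\lesssim\e_1^2(Z+B)+\e_1\eta$. Integrate this from $\tau$ to $t$, multiply by $\tau^{1/8}$, and take the supremum over $1\leq\tau\le t$. We obtain
\[
B^*(t)\le t^{1/8}B(t)+C\e_1^2\big(Z^*(t)+B^*(t)\big)+C\e_1\eta^*(t).
\]
Together with \eqref{Zstar}, this yields $Z^*(t)\lesssim t^{1/8}(B(t)+\e_1\eta(t))$. The bound for $X$ follows from \eqref{XZ}, and Proposition \ref{propw} is proved. \qed

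\section{Pointwise estimate}\label{secpt}

\subsection{Asymptotics for $|x|\gg\sqrt t$}
Here we use only \eqref{veq} and \eqref{vb}. For $y\neq0$ put
\[
y_0=\min(|y|,1),\qquad\zeta=\zeta(t,y)=y_0\sqrt t.
\]

\begin{lem}\label{lemosc}
If $t\le T_*$, $\zeta\ge16$ and $|\xi|\le t^{-1/2}$, then $|v(t,y+\xi)-v(t,y)|\lesssim\e_1\zeta^{-\nu}$.
\end{lem}

\begin{proof}
Fix $t,y,\xi$, and let $t_1=t\zeta^{-\alpha}$. Then $t_1\ge\zeta$ and $t_1^{-1/2}\le y_0/4$. Let $\chi$ be a bump function at scale $y_0$, supported within $y_0/2$ of $y$, with $\chi(y)=1$. For $t_1\le\tau\le t$ set
\[
w(\tau)=\chi\,\big(v(\tau,\cdot+\xi)-v(\tau,\cdot)\big).
\]
All points at which $v$ is evaluated are at distance at least $y_0/4\ge\tau^{-1/2}$ from the origin. So \eqref{vb} gives
\[
\|w(t_1)\|_2\lesssim\e_1t^{-1/2}t_1^{1/4},\qquad\|\partial_yw(t)\|_2\lesssim\e_1t^{1/4}.
\]
By \eqref{veq}, $(i\partial_\tau+\tau^{-2}\partial_y^2)w=G_1+G_2+G_3$, where
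\[
|G_1|\lesssim\frac{\e_1^2}\tau|w|,\qquad\|G_2\|_2\lesssim\e_1\big(y_0^{-1}\tau^{-7/4}+\tau^{-5/4-\alpha}\big),\qquad\|G_3\|_1\lesssim\e_1y_0^{-1}\tau^{-2}.
\]
Here $G_1$ comes from the nonlinearity, $G_2$ from the cutoff and $R_v$, and $G_3$ from the potential.

In the time variable $-1/\tau$ this is the free Schr\"odinger equation, with sources $\tau^2G_j$, on an interval of length at most $1/t_1$. By the $L^{4/3}L^1$ Strichartz estimate, $G_3$ contributes $O(\e_1y_0^{-1}t_1^{-3/4})$ to $\|w\|_2$. Duhamel's formula and Gronwall's lemma give
\begin{align*}
t^{1/4}\|w(t)\|_2&\lesssim\e_1t^{1/4}(t/t_1)^{C\e_1^2}\big(t^{-1/2}t_1^{1/4}+y_0^{-1}t_1^{-3/4}+t_1^{-1/4-\alpha}\big)\\
&\lesssim\e_1\zeta^{C\alpha\e_1^2}\big(\zeta^{-\alpha/4}+\zeta^{-1+3\alpha/4}+\zeta^{-3\alpha/4}\big)\lesssim\e_1\zeta^{-\alpha/5}.
\end{align*}
We conclude by $\|w\|_\infty^2\le\|w\|_2\|\partial_yw\|_2$.
\end{proof}

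Take $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$, and define the wave packet average
\[
\Gamma(t,y)=\int v(t,y+\sigma/\sqrt t)\,\phi(\sigma)\,d\sigma.
\]

\begin{prop}\label{propouter}
For $t\le T_*$ and $\zeta\ge16$,
\begin{equation}\label{Gamma}
\Gamma=v+O(\e_1\zeta^{-\nu}),\qquad it\partial_t\Gamma=\lambda|\Gamma|^2\Gamma+O(\e_1\zeta^{-\nu}).
\end{equation}
\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{lemosc}. By \eqref{veq}, with $v$ and $R_v$ evaluated at $y+\sigma/\sqrt t$,
\[
it\partial_t\Gamma=\int v\,\big(\tfrac i2\sigma\phi-\phi'\big)'\,d\sigma+\int\big(\lambda N(v)+tV(ty+\sigma\sqrt t)v+tR_v\big)\phi\,d\sigma.
\]
The kernel in the first integral has mean zero, so that integral is $O(\e_1\zeta^{-\nu})$ by Lemma \ref{lemosc}. The same lemma allows us to replace $N(v)$ by $N(\Gamma)$. By \eqref{vb} the potential contributes $O(\e_1/\zeta)$, and $R_v$ contributes $O(\e_1t^{-\alpha})$.
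\end{proof}

\subsection{The asymptotic ODE at zero energy}
Proposition \ref{propw} implies
\begin{equation}\label{central}
\big|\sqrt t\,e^{-ix^2/4t}U(t,x)-a(t)\vp(x)\big|\lesssim\jb{z}^{1/2}\big(|\Delta||a|^3+\e_1\eta\big).
\end{equation}
In the generic case this follows from \eqref{hardy}. In the resonant case it follows from \eqref{h} and \eqref{gb}. It remains to control $a$.

\begin{prop}\label{propa}
In the resonant case, for almost every $t\in[1,T_*]$,
\begin{equation}\label{aode}
it\dot a=\omega a-\Big(\frac\pi2+3i\log2\Big)\theta_+\theta_-\Delta^2|a|^4a+O\big(\Delta^2|a|^6+\e_1\eta\big).
\end{equation}
Consequently,
\begin{equation}\label{damp}
t\frac d{dt}|a|=-\big(3\log2+O(|a|)\big)\theta_+\theta_-\Delta^2|a|^5+O(\e_1\eta).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{gb}, \eqref{rho} and the definition of $Z$,
\[
(\partial_zh)(t,\pm z)=\rho_\pm^{-1}b\,\Theta_\omega(z)+O_{L^2(z>0)}(Z+\e_1\eta).
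\]
Let $\kappa_1=E(0)^{-1}\int_0^\infty\Theta_\omega E$ and $\kappa_2=E(0)^{-1}\int_0^\infty\overline{\Theta_\omega}E$. Up to errors $O(Z+\e_1\eta)$,
\[
M_\pm[h]=h(t,0)\pm\rho_\pm^{-1}b\kappa_1,\qquad M_\pm[\bar h]=\overline{h(t,0)}\pm\rho_\pm^{-1}\bar b\kappa_2.
\]
Since $\theta_+/\rho_+=\theta_-/\rho_-$, the first relation in \eqref{h} gives $h(t,0)=O(Z+\e_1\eta)$. Substitute in \eqref{a1} and use $a^2\bar b=|a|^2b$:
\[
it\dot a=\omega a+\lambda(\theta_+-\theta_-)|a|^2b\,(2\kappa_1+\kappa_2)+O\big(|a|^2Z+\e_1X^2+\e_1\eta\big).
\]
Here $\lambda(\theta_+-\theta_-)b=\theta_+\theta_-\Delta^2|a|^2a$. Now \eqref{const} and Proposition \ref{propw} give \eqref{aode}. Since $\omega$ is real and $\theta_\pm\approx1$, \eqref{damp} follows.
\end{proof}

\subsection{Proof of the $L^\infty$ bound}

\begin{proof}[Proof of Proposition \ref{propboot}]
Let $K\ge16$ and $T_0\ge K^2$, and put
\[
\eta_0=\sup_{t\ge T_0}\eta(t)+\int_{T_0}^\infty\eta(t)\frac{dt}t.
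\]
By \eqref{etaint}, $\eta_0\to0$ as $T_0\to\infty$. Let $T_0\le t\le T_*$. The first term on the right of \eqref{damp} is nonpositive. With \eqref{U4} at time $T_0$, this gives $|a(t)|\le C(T_0)\e+C\e_1\eta_0$. So, by \eqref{central},
\begin{equation}\label{in}
|v(t,y)|\le C(T_0)\e+CK^{1/2}\e_1(\eta_0+\e_1^2)\qquad\text{if }|y|\sqrt t\le K.
\end{equation}
If $|y|\sqrt t>K$, let $t'=\max(T_0,K^2/y^2)\le t$. Then $\zeta(t',y)\ge K$, and integrating \eqref{Gamma} gives
\[
|v(t,y)|\le|v(t',y)|+C\e_1K^{-\nu}.
\]
The value $v(t',y)$ is bounded by \eqref{local} if $t'=T_0$, and by \eqref{in} otherwise. Using also \eqref{U2}, and \eqref{local} for $t\le T_0$, we obtain
\[
\sup_{0<t\le T_*}\sqrt t\,\|u(t)\|_\infty\le C(T_0)\e+C\e_1\big(K^{-\nu}+K^{1/2}(\eta_0+\e_1^2)\big),
\]
with $C$ independent of $K$ and $T_0$. Choose $K$ large, then $T_0$ large, then $C_0=4C(T_0)$, and finally $\bar\e$ small. The right side is then at most $\e_1/2$. The unconditional bound on $(0,T_0]$ is \eqref{local}.
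\end{proof}

From now on all the preceding estimates hold for every $t\ge1$, with $\e_1\approx\e$.

\subsection{Proof of Theorem \ref{main}}
We have proved \eqref{decay}. Fix $y\ne0$. By \eqref{Gamma}, $t\partial_t|\Gamma|=O(\e\zeta^{-\nu})$, so $|\Gamma|=c(y)+O(\e\zeta^{-\nu})$ for some $c(y)\ge0$. It follows that
\[
t\partial_t\big(\Gamma e^{i\lambda c(y)^2\log t}\big)=O(\e\zeta^{-\nu}).
\]
Hence $\Gamma e^{i\lambda c(y)^2\log t}$ has a limit $W(y)$, with $|W(y)|=c(y)\lesssim\e$, and $\Gamma=\Omega_t(W)+O(\e\zeta^{-\nu})$. The convergence is locally uniform in $y\ne0$, so $W$ is continuous there. With \eqref{Gamma} and \eqref{U2}, this proves \eqref{outer} for $\zeta\ge16$. For $\zeta<16$, \eqref{outer} follows from \eqref{decay}.

Let $L\ge1$, and let $\chi_L$ be a smooth cutoff vanishing on $|y|\le L$ and equal to $1$ on $|y|\ge2L$. By \eqref{veq} and \eqref{vb}, $|\frac d{dt}\int\chi_L|v|^2dy|\lesssim t^{-5/4}$ uniformly in $L$. Thus, for every $t_0\geq1$,
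\[
\limsup_{L\to\infty}\ \sup_{t\ge t_0}\int\chi_L|v|^2\,dy\lesssim t_0^{-1/4}.
\]
Together with Fatou's lemma and bounded pointwise convergence, this shows that $W\in L^2$ and $v-\Omega_t(W)\to0$ in $L^2_y$. By \eqref{U2} the remainder in \eqref{outer} tends to zero in $L^2_x$. Conservation of mass gives $\|W\|_2=\|u_0\|_2$.

In the resonant case, \eqref{damp} shows that $|a(t)|+C\e\int_t^\infty\eta\,d\tau/\tau$ is nonincreasing, and that $\int_1^\infty\Delta^2|a|^5\,dt/t<\infty$. So $|a|$ has a limit. Since $\Delta\to1-\ell^2$, the limit is zero if $\ell\ne1$. In every case $\Delta|a|^3\to0$, and \eqref{inner} follows from \eqref{central} and \eqref{U2}. \qed

\subsection{Proof of Theorem \ref{rates}}
We may assume $\gamma\le2$. Split the integral in \eqref{eta} at $|x|=t^{1/4}$. Lemma \ref{lemphi} gives
\[
\eta(t)\lesssim t^{-\beta},\qquad\beta=\min\big(\alpha,(\gamma-1)/4\big).
\]
We take $\beta_0=\beta\nu/3$.

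\medskip\noindent{\it Generic and balanced potentials.}
In the balanced case, Lemma \ref{lemphi} gives $\vp(x)=1+O(t^{-\beta})$ for $|x|\ge\sqrt t$. So \eqref{aode} reads $it\dot a=\lambda|a|^2a+O(\e t^{-\beta})$. As above, $a=\Omega_t(W_0)+O(\e t^{-\beta})$ for some $W_0\in\mathbb C$. In the generic case set $W_0=0$. By \eqref{central} and \eqref{U2},
\begin{equation}\label{match}
\sqrt t\,e^{-ix^2/4t}u(t,x)=\Phi(x)\Omega_t(W_0)+O(\e t^{-\beta/2})\qquad\text{for }|z|\le t^\beta.
\end{equation}
For $|z|\ge t^\beta$, \eqref{uniform} follows from \eqref{outer}.

On bounded sets, $\Omega_t$ and its inverse have Lipschitz constant $O(1+\log t)$. Comparing \eqref{match} with \eqref{outer} at $|z|=t^\beta$, we obtain
\[
|W(y)-W_0|\lesssim\e t^{-\beta\nu/2}\qquad\text{for }|y|=t^{\beta-1/2}.
\]
As $t\geq1$ is arbitrary, this bound holds for $0<|y|\le t^{\beta-1/2}$ as well. Set $W(0)=W_0$. We may then replace $W_0$ by $W(x/t)$ in \eqref{match}, with error $O(\e t^{-\beta_0})$. This proves \eqref{uniform}.

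\medskip\noindent{\it Unbalanced potentials.}
Let $A(\tau)=|a(e^\tau)|$. We know that $A\to0$, and $12\log2\cdot\theta_+\theta_-\Delta^2\to\Lambda$. So \eqref{damp} becomes
\begin{equation}\label{A}
A'=-\big(\Lambda/4+o(1)\big)A^5+O(\e e^{-\beta\tau}).
\end{equation}
For small $\e$, \eqref{damp} also gives $A'\ge-\frac\beta6A-C\e e^{-\beta\tau}$ for $\tau\ge0$. Hence there is $C_1$ such that
\[
e^{\beta\tau/6}A(\tau)\ge e^{\beta\tau_0/6}\big(A(\tau_0)-C_1\e e^{-\beta\tau_0}\big),\qquad\tau\ge\tau_0\ge0.
\]
If $A(\tau)\le C_1\e e^{-\beta\tau}$ for all $\tau\geq0$, then \eqref{central} and \eqref{U2} give the first alternative. Otherwise $A(\tau)\ge ce^{-\beta\tau/6}$ for large $\tau$, with $c>0$. The last term in \eqref{A} is then $o(A^5)$, so $(A^{-4})'\to\Lambda$. Thus $|a(t)|=(1+o(1))(\Lambda\log t)^{-1/4}$, and \eqref{central} and \eqref{U2} give \eqref{law}.

Finally, suppose that $|\int\vp u_0|\ge\e^{1+\beta_0}$. At $t=\e^{-2}$ the error in \eqref{U4} is $O(\e^{1+\mu})$. So $|a(t)|\gtrsim\e^{1+\beta_0}$, which exceeds $C_1\e t^{-\beta}=C_1\e^{1+2\beta}$ for small $\e$. The second alternative therefore holds. \qed

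\appendix
\section{Useful bounds and examples}

\subsection{Proof of Lemma \ref{lemTheta}}\label{secTheta}
Let $F(z)=e^{-iz^2/4}E(z)$. Integration by parts gives $F=2i/z+O(z^{-3})$ as $z\to\infty$. Thus $|F|\lesssim\jb{z}^{-1}$ and $|\Re F|\lesssim\jb{z}^{-2}$. For a real continuous function $f$ with $\|f\|:=\sup_{z\ge0}\jb{z}^2|f(z)|<\infty$, put
\[
S[f](z)=1+\int_0^zf,\qquad\Theta[f](z)=-F(z)S[f](z)-e^{-iz^2/4}\int_z^\infty Ef.
\]
Then $(e^{iz^2/4}\Theta[f])'=e^{iz^2/4}S[f]$, which is the first equation in \eqref{Theta}. Since $S[f]$ is real,
\[
|S[f]|+\jb{z}|\Theta[f]|+\jb{z}^2|\Re\Theta[f]|\lesssim1+\|f\|.
\]
So $f\mapsto\Re\Theta[f]$ is a bounded affine map for the norm $\|\cdot\|$. For small $\omega$, the equation $f=2\omega\Re\Theta[f]$ is solved by a convergent power series in $\omega$. This gives $\Theta_\omega$ and $S_\omega$ with the stated bounds, and $\Theta_0=-F$.

It remains to check \eqref{const} at $\omega=0$. Let $I_1=\int_0^\infty FE\,dz$ and $I_2=\int_0^\infty\bar FE\,dz$. Since $E'=-e^{iz^2/4}$,
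\[
I_2=-\frac12\int_0^\infty(E^2)'\bar E\,dz=\frac12E(0)|E(0)|^2-\frac12I_1=\frac\pi2E(0)-\frac12I_1.
\]
The representation
\[
F(z)=e^{i\pi/4}\int_0^\infty\exp\Big(-\frac{\sigma^2}4+\frac{ie^{i\pi/4}\sigma z}2\Big)d\sigma
\]
shows that $|F|\lesssim\jb{z}^{-1}$ in the sector $0\le\arg z\le\pi/4$. We may therefore rotate the contour in $I_1=\int_0^\infty e^{iz^2/4}F^2\,dz$ to $z=2e^{i\pi/4}r$. On this ray $E=E(0)\operatorname{erfc}r$, so
\[
I_1=2i\sqrt\pi\,E(0)\int_0^\infty e^{r^2}(\operatorname{erfc}r)^2\,dr.
\]
We have $(\operatorname{erfc}r)^2=\frac4\pi\int_1^\infty e^{-r^2(1+\sigma^2)}\frac{d\sigma}{1+\sigma^2}$, because both sides vanish at infinity and have the same derivative for $r>0$. Thus
\[
\int_0^\infty e^{r^2}(\operatorname{erfc}r)^2\,dr=\frac2{\sqrt\pi}\int_1^\infty\frac{d\sigma}{\sigma(1+\sigma^2)}=\frac{\log2}{\sqrt\pi}.
\]
Hence $I_1=2iE(0)\log2$, and $-(2I_1+I_2)/E(0)=-\frac\pi2-3i\log2$. \qed

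\subsection{Optimality of the hypotheses}\label{secopt}
Let $V\in L^1$ be real, and let $u^\e$ be the solution with datum $\e\phi$. By the local theory, $u^\e(t)/\e\to e^{-itH}\phi$ in $L^2$ as $\e\to0$. So if \eqref{data} implies \eqref{decay}, then
\begin{equation}\label{lin}
\|e^{-itH}\phi\|_\infty\lesssim t^{-1/2}\|\jb{x}^s\phi\|_2,\qquad t>0.
\end{equation}
This fails when $\phi$ is a bound state.

For $V=0$, evaluating at $(t,x)=(1,0)$ gives $|\int e^{ix^2/4}\phi\,dx|\lesssim\|\jb{x}^s\phi\|_2$ for $\phi\in C_c^\infty$. This requires $\jb{x}^{-s}\in L^2$, that is, $s>1/2$.

Finally, let $w=\jb{x}^{-1/4}$ and $V=w''/w=O(\jb{x}^{-2})$. Then $V\in L^1_\gamma$ for all $\gamma<1$. The factorization of $H$ through $\partial_x-w'/w$ shows that $H\ge0$, and zero is not an eigenvalue because $w\notin L^2$. There are no positive eigenvalues because $V\in L^1$. For $w_L=w\chi(x/L)$ we have $\|w_L\|_1\lesssim L^{3/4}$ and $\|Hw_L\|_1\lesssim L^{-5/4}$. If \eqref{lin} held for some $s$, then every $\phi\in C_c^\infty$ would satisfy
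\[
|\jb{\phi,w_L}|\le|\jb{e^{-iL^2H}\phi,w_L}|+\int_0^{L^2}|\jb{e^{-itH}\phi,Hw_L}|\,dt\lesssim_\phi L^{-1/4}.
\]
Letting $L\to\infty$ gives $\int\phi w=0$ for every such $\phi$, a contradiction.

\end{document}
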